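\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[text={33pc,605pt},centering]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\cE}{\mathcal E}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{\mathbf 1}
\newcommand{\Ceff}{C_{\mathrm{eff}}}

\begin{document}

\title[Optimal Moment Conditions for the RCM]{Optimal Moment Conditions in the Quenched Local Limit Theorem for the Random Conductance Model}
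\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{60K37; 60F17; 60J35; 39A12}
\keywords{Random conductance model, local limit theorem, invariance principle, speed measure, ergodic environment.}

\begin{abstract}
We consider a random walk on $\Z^d$ with stationary ergodic conductances $\om$ and a general speed measure $\theta$. We determine all $p,q,r\in[1,\infty]$ for which $\om\in L^p$, $1/\om\in L^q$ and $\theta\in L^r$ imply the quenched local limit theorem. For $d\geq3$ the condition is $1/p+1/q<2/(d-1)$ and $1/q+1/r<2/d$. For $d=2$ it is $1/q+1/r\leq1$ and $r>1$. In every other case, the critical ones included, we construct a counterexample. We also show that first moments suffice, in all dimensions, for the quenched invariance principle and for a quenched local limit theorem in total variation.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Model}
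Let $d\geq2$ and let $E_d$ be the set of nearest-neighbour edges of $\Z^d$. An environment is an element $\om$ of $\Omega:=(0,\infty)^{E_d}$. We set
\[
\mu^\om(x):=\sum_{y\sim x}\om(x,y),\qquad \nu^\om(x):=\sum_{y\sim x}\frac1{\om(x,y)},
\]
and denote the shifts by $(\tau_z\om)(x,y):=\om(x+z,y+z)$. Let $\bP$ be a probability measure on $\Omega$, with expectation $\E$. Given a speed measure $\theta^\om:\Z^d\to(0,\infty)$, the \emph{random conductance model} (RCM) is the Markov chain $X$ with generator
\[
\mathcal L^\om_\theta f(x):=\frac1{\theta^\om(x)}\sum_{y\sim x}\om(x,y)\big(f(y)-f(x)\big).
\]
Its law when started at $x$ is $P^\om_x$, and its heat kernel is
\[
p^\om_\theta(t,x,y):=P_x^\om[X_t=y]/\theta^\om(y).
\]
The choices $\theta^\om\equiv1$ and $\theta^\om=\mu^\om$ give the variable speed and the constant speed random walk (VSRW and CSRW).

\subsection{Main Results}
The following is in force throughout.

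\begin{assumption}\label{ass:main}
\begin{enumerate}[(i)]
\item $\bP$ is stationary and ergodic under $(\tau_z)_{z\in\Z^d}$.
\item $\theta$ is measurable and $\theta^\om(x)=\theta^{\tau_x\om}(0)$ for all $x$, $\bP$-a.s.
\item $\E[\mu^\om(0)+\nu^\om(0)+\theta^\om(0)]<\infty$.
\end{enumerate}
\end{assumption}

We begin with the quenched functional central limit theorem (QFCLT), which identifies the limit in all later statements.

\begin{theorem}[QFCLT]\label{thm:qfclt}
Suppose Assumption~\ref{ass:main} holds. For $\bP$-a.e.\ $\om$, the process $(n^{-1}X_{n^2t})_{t\geq0}$ converges in law under $P^\om_0$, as $n\to\infty$, to a Brownian motion with a deterministic non-degenerate covariance matrix $\Sigma^2$.
\end{theorem}

For $d=2$ this is due to Biskup \cite{Bi11}. For $d\geq3$ it was known when $\om(e)\in L^p$ and $1/\om(e)\in L^q$ with $1/p+1/q<2/d$ \cite{ADS15}, and more generally with $1/p+1/q<2/(d-1)$ \cite{BS20}. The case $p=q=1$ has been believed to be the optimal one, see \cite[Section~1.2]{ADS15} and \cite[Section~3.1]{An25}, and to our knowledge it was open. Barlow, Burdzy and Tim\'ar \cite{BBT16} showed that the QFCLT can fail when only moments of order less than one are finite.

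Let $k_t$ be the centred Gaussian density with covariance $t\Sigma^2$, and let $a:=\E[\theta^\om(0)]^{-1}$. For $p,q,r\in[1,\infty]$ we consider the moment condition
\begin{equation}\label{eq:M}
\mu^\om(0)\in L^p(\bP),\qquad \nu^\om(0)\in L^q(\bP),\qquad\theta^\om(0)\in L^r(\bP).
\end{equation}

\begin{definition}
A triple $(p,q,r)\in[1,\infty]^3$ is \emph{admissible} if
\begin{align*}
\frac1p+\frac1q<\frac2{d-1}\quad&\text{and}\quad\frac1q+\frac1r<\frac2d&&\text{when }d\geq3,\\
\frac1q+\frac1r\leq1\quad&\text{and}\quad r>1&&\text{when }d=2.
\end{align*}
\end{definition}

Our main result is that admissibility is necessary and sufficient for \eqref{eq:M} to imply the quenched local limit theorem.

\begin{theorem}[Quenched local limit theorem]\label{thm:llt}
Suppose Assumption~\ref{ass:main} holds, and \eqref{eq:M} holds for an admissible triple. Then, for $\bP$-a.e.\ $\om$,
\begin{equation}\label{eq:llt}
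\lim_{n\to\infty}\sup_{|x|\leq K}\sup_{t\in[T_1,T_2]}\big|n^dp^\om_\theta(n^2t,0,\lfloor nx\rfloor)-ak_t(x)\big|=0\quad\text{for all }K>0,\ 0<T_1<T_2.
\end{equation}
\end{theorem}

\begin{theorem}[Optimality]\label{thm:sharp}
Let $(p,q,r)\in[1,\infty]^3$ not be admissible. Then there are $\bP$ and $\theta$ satisfying Assumption~\ref{ass:main} and \eqref{eq:M} such that \eqref{eq:llt} fails for $\bP$-a.e.\ $\om$. If $r=\infty$ one can take $\theta^\om\equiv1$, and if $r=p$ one can take $\theta^\om=\mu^\om$.
\end{theorem}

\begin{remark}
(i) For general speed measures, Andres and Taylor \cite{AT21} proved \eqref{eq:llt} assuming that $(\mu/\theta)^{p_0}\theta$, $\nu^q$, $\theta^r$ and $1/\theta$ are integrable, where
\[
\frac1r+\frac1{p_0}\frac{r-1}r+\frac1q<\frac2d.
\]
By H\"older's inequality, this implies \eqref{eq:M} for some $p\leq r$ with $1/p+1/q<2/d$. Theorem~\ref{thm:llt} therefore contains their quenched theorem. It needs no moments of $1/\theta$ or $\mu/\theta$.

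(ii) For the VSRW the best previous result is that of Bella and Sch\"affner \cite{BS22}. It requires $p>1$, $q>d/2$ and $1/p+1/q<2/(d-1)$, and the extension to general speed measures is raised as a question in \cite[Remark~1]{BS22}. Our theorems show that this range is exact for $d\geq3$, while for $d=2$ first moments are enough.

(iii) For the CSRW, \eqref{eq:llt} was proved for $1/p+1/q<2/d$ by Andres, Deuschel and Slowik \cite{ADS16}. This range is again exact for $d\geq3$. For $d=2$ the result extends to the critical line $1/p+1/q=1$, except for the point $(p,q)=(1,\infty)$.
\end{remark}

Counterexamples beyond the critical exponents were given in \cite[Theorem~5.4]{ADS16} for the CSRW, and in \cite[Proposition~1.5]{DF20} for the VSRW with $d\geq4$, $q=\infty$ and $p<(d-1)/2$. For elliptic equations in the continuum, local boundedness holds if $1/p+1/q<2/(d-1)$ \cite{BS21}. Armstrong, Avelin, Kuusi and Turpeinen \cite{AAKT26} recently showed that for $d\geq3$ it fails at equality, using conducting cylinders inside insulating sheaths. The example in Section~\ref{sec:funnel} has the same cross-section. To disturb the heat kernel, however, it must carry the walk over a macroscopic distance at a vanishing cost in moments, and this is achieved by letting the cylinder widen exponentially.

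Outside the admissible range it is only the uniformity in $x$ that breaks down.

\begin{theorem}[Local limit theorem in total variation]\label{thm:tv}
Suppose Assumption~\ref{ass:main} holds. Then, for $\bP$-a.e.\ $\om$ and all $0<T_1<T_2$,
\[
\lim_{n\to\infty}\sup_{t\in[T_1,T_2]}\sum_{x\in\Z^d}\big|p^\om_\theta(n^2t,0,x)-a\,n^{-d}k_t(x/n)\big|\,\theta^\om(x)=0.
\]
\end{theorem}

The proofs in \cite{ADS16,AT21,BS22} follow \cite{BH09} and combine the QFCLT with a H\"older estimate obtained by Moser or De Giorgi iteration. We argue differently. Theorem~\ref{thm:tv} gives convergence outside a set of small measure, and we show that the walk leaves any such set quickly and close to its starting point. Each of these two properties follows from a deterministic inequality, and each accounts for one of the two constraints on $(p,q,r)$. Our results concern the quenched, static model. We do not address the annealed and time-dependent theorems of \cite{AT21}; see \cite{ACSY26} for recent annealed bounds.

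\subsection{Notation}
We usually drop the superscript $\om$. Constants $c$ are deterministic, constants $C$ may also depend on $\om$ and on fixed parameters, and both may change from line to line. We write $|x|$ for the maximum norm and $B(n):=\{x\in\Z^d:|x|\leq n\}$. For $A\subset\Z^d$, $|A|$ is its cardinality, $f(A):=\sum_{x\in A}f(x)$, and $T_A:=\inf\{t\geq0:X_t\notin A\}$. The norms $\|\cdot\|_{\ell^p(A)}$ are not normalised, and $\|\cdot\|_\theta$ is the norm of $\ell^2(\Z^d,\theta)$.

The Dirichlet form is $\cE(f,g):=\sum_{e}\om(e)\nabla f(e)\nabla g(e)$, with $\cE(f):=\cE(f,f)$. The semigroup $(P_t)$ of $X$ is self-adjoint on $\ell^2(\Z^d,\theta)$, so by the spectral theorem
\begin{equation}\label{eq:spectral}
\cE(P_tf)\leq t^{-1}\|f\|_\theta^2,\qquad\|\partial_tP_tf\|_\theta\leq t^{-1}\|f\|_\theta.
\end{equation}
We abbreviate $u_t(x):=p_\theta^\om(t,0,x)=p^\om_\theta(t,x,0)\leq1/\theta(0)$. For any stopping time $\sigma\leq t$, the strong Markov property gives
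\begin{equation}\label{eq:stop}
u_t(x)=E_x\big[u_{t-\sigma}(X_\sigma)\big].
\end{equation}
We will use the Sobolev inequality for finitely supported $f$ on $\Z^m$:
\begin{equation}\label{eq:sob}
\|f\|_{\ell^{ms/(m-s)}}\leq c\,\|\nabla f\|_{\ell^s},\qquad1\leq s<m.
\end{equation}

\subsection{Structure of the Paper}
Theorems~\ref{thm:qfclt} and~\ref{thm:tv} are proved in Section~\ref{sec:first}, and Theorem~\ref{thm:llt} in Section~\ref{sec:llt}. Section~\ref{sec:sharp} contains the counterexamples for Theorem~\ref{thm:sharp}.

\section{Limit Theorems under First Moment Conditions}\label{sec:first}

\subsection{Ergodic Theorems and the Corrector}
Let $(Y_k)_{k\geq0}$ be the jump chain of $X$, and let $\bQ(d\om):=\mu^\om(0)\bP(d\om)/\E[\mu(0)]$. The chain $(\tau_{Y_k}\om)$ is stationary, reversible and ergodic under $\bQ$. The same holds for $(\tau_{X_t}\om)$ under $a\theta^\om(0)\bP(d\om)$; see \cite{Bi11} and \cite[Lemma~2.4]{ADS15}. By Birkhoff's theorem, the time $S_m$ of the $m$-th jump satisfies
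\begin{equation}\label{eq:clock}
S_m/m\to\E[\theta(0)]/\E[\mu(0)]\in(0,\infty)\quad\text{a.s.}
\end{equation}
Thus $X$ does not explode, and functional central limit theorems pass between the continuous and the discrete clock.

Let $0\leq f\in L^1(\bP)$. The Dunford--Schwartz ergodic theorem \cite{Kr85}, applied to $f/\theta(0)$ and the semigroup of $(\tau_{X_t}\om)$, gives
\begin{equation}\label{eq:DS}
\lim_{T\to\infty}\frac1T\int_0^T\sum_xf(\tau_x\om)\,u_t(x)\,dt=a\,\E[f]\quad\bP\text{-a.s.}
\end{equation}
The spatial ergodic theorem and the bound $f\leq M+f\ind_{\{f>M\}}$ show that, $\bP$-a.s., for every $K$,
\begin{equation}\label{eq:UI}
\lim_{\delta\to0}\limsup_{n\to\infty}\ \sup\Big\{n^{-d}\sum_{x\in A}f(\tau_x\om):A\subset B(Kn),\ |A|\leq\delta n^d\Big\}=0.
\end{equation}

The next statement is \cite[Propositions~2.3, 2.5 and~2.9]{ADS15}, with part (b) transferred to the jump chain by \eqref{eq:clock}.

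\begin{proposition}\label{prop:corr}
Under Assumption~\ref{ass:main} there is $\chi:\Omega\times\Z^d\to\R^d$ with
\[
\E\Big[\sum_{x\sim0}\om(0,x)|\chi(\om,x)|^2\Big]<\infty
\]
such that the following hold for $\bP$-a.e.\ $\om$.
\begin{enumerate}[(a)]
\item $\chi(\om,x+z)-\chi(\om,x)=\chi(\tau_x\om,z)$ for all $x,z\in\Z^d$.
\item $M_k:=Y_k-\chi(\om,Y_k)$ is a $P_0^\om$-martingale. Its diffusive rescaling converges in law to a Brownian motion with a deterministic non-degenerate covariance matrix.
\item $n^{-d-1}\sum_{z\in B(n)}|\chi(\om,z)|\to0$ as $n\to\infty$.
\end{enumerate}
\end{proposition}

\subsection{Proof of the Invariance Principle}
As in \cite{MP07,BP07}, we control the corrector only on a set of good sites and treat the excursions from that set separately. Here the good set comes from Egorov's theorem, and nothing is known about its geometry. The excursions are instead controlled by the forward--backward martingale decomposition of Lyons and Zheng \cite{LZ88}.

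For measurable $G\subset\Omega$ with $\bP(G)>0$, let $\mathbf P_G:=\bQ(d\om\,|\,G)P_0^\om$, with expectation $\mathbf E_G$. Let $0=R_0<R_1<\dots$ be the times $k$ at which $\tau_{Y_k}\om\in G$.

\begin{lemma}\label{lem:exc}
We have $\mathbf E_G\big[\max_{k\leq R_1}(|Y_k|^2+|M_k|^2)\big]<\infty$.
\end{lemma}

\begin{proof}
Write $R=R_1$. For $f\geq0$, Kac's formula reads
\[
\mathbf E_G\Big[\sum_{k<R}f(\tau_{Y_k}\om)\Big]=\frac1{\bQ(G)}\int f\,d\bQ.
\]
Take $f(\om)=E_0^\om[|M_1|^2]$, which is $\bQ$-integrable. Doob's inequality then gives the claim for $M$.

Let $b(x):=E_x^\om[Y_1]-x$, so that $|b|\leq1$. The martingale $N_k:=Y_k-\sum_{j<k}b(Y_j)$ has bounded increments and $\mathbf E_G[R]<\infty$. Hence $\max_{k\leq R}|N_k|\in L^2(\mathbf P_G)$.

Under $\bQ(d\om)P_0^\om$, the weight of $\om$ together with a path $0=y_0,\dots,y_m$ is proportional to
\[
\bP(d\om)\prod_{k=1}^m\om(y_{k-1},y_k)\prod_{k=1}^{m-1}\mu^\om(y_k)^{-1}.
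\]
By stationarity, this weight is invariant under $(\om,(y_k))\mapsto(\tau_{y_m}\om,(y_{m-k}-y_m))$. So is the event $\{\om\in G,\,R=m\}$. Therefore
\[
\widehat N_k:=Y_{R-k}-Y_R-\sum_{j<k}b(Y_{R-j}),\qquad0\leq k\leq R,
\]
has the same law under $\mathbf P_G$ as $(N_k)_{k\leq R}$. Since $\widehat N_R-\widehat N_{R-k}=-Y_k-\sum_{j=1}^kb(Y_j)$, we have
\[
2Y_k=N_k-\big(\widehat N_R-\widehat N_{R-k}\big)+b(Y_0)-b(Y_k),\qquad k\leq R.
\]
The claim for $Y$ follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:qfclt}]
By Egorov's theorem there is a set $G$, with $\bP(G)$ as close to one as we wish, on which the convergence in Proposition~\ref{prop:corr}(c) is uniform. Suppose that $\om$ and $\tau_x\om$ both lie in $G$, and let $n=|x|$. Averaging the identity $\chi(\om,x)=\chi(\om,x+z)-\chi(\tau_x\om,z)$ over $z\in B(n)$ gives
\[
|\chi(\om,x)|\leq\frac1{|B(n)|}\Big(\sum_{z\in B(2n)}|\chi(\om,z)|+\sum_{z\in B(n)}|\chi(\tau_x\om,z)|\Big)=o(n),
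\]
uniformly in such $x$. Hence, for a.e.\ $\om\in G$ and every $\eps\in(0,1/2)$, there is $C_\eps$ with
\[
|\chi(\om,Y_{R_i})|\leq\eps|Y_{R_i}|+C_\eps\qquad\text{for all }i.
\]
As $Y=M+\chi$, it follows that $|\chi(\om,Y_{R_i})|\leq2\eps|M_{R_i}|+2C_\eps$.

Now let
\[
D_i:=\max_{R_i\leq k\leq R_{i+1}}\big(|Y_k-Y_{R_i}|+|M_k-M_{R_i}|\big).
\]
The shift induced on $G$ preserves $\mathbf P_G$. Together with Proposition~\ref{prop:corr}(a), this shows that the $D_i$ are identically distributed. They are square integrable by Lemma~\ref{lem:exc}. By the Borel--Cantelli lemma, $\max_{i\leq m}D_i=o(\sqrt m)$ holds $\mathbf P_G$-a.s. Since $R_i\geq i$, we obtain
\[
\max_{k\leq m}|\chi(\om,Y_k)|\leq2\eps\max_{k\leq m}|M_k|+2C_\eps+\max_{i\leq m}D_i.
\]
By Proposition~\ref{prop:corr}(b), $m^{-1/2}\max_{k\leq m}|M_k|$ is tight. As $\eps$ is arbitrary,
\[
m^{-1/2}\max_{k\leq m}|\chi(\om,Y_k)|\to0
\]
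in $P_0^\om$-probability for a.e.\ $\om\in G$, and therefore for a.e.\ $\om\in\Omega$. Proposition~\ref{prop:corr}(b) and \eqref{eq:clock} complete the proof.
\end{proof}

\subsection{Convergence in Total Variation}
Assumption~\ref{ass:main} does not yield a pointwise bound on $u_t$. The following truncated version of Nash's argument \cite{Na58} takes its place.

\begin{lemma}\label{lem:ui}
For every $\eps>0$ there is $\Lambda<\infty$ such that, $\bP$-a.s.,
\[
\sum_x\theta(x)\big(u_T(x)-\Lambda T^{-d/2}\big)_+\leq\eps\qquad\text{for all large }T.
\]
\end{lemma}

\begin{proof}
For $\lambda>0$ let
\[
w_t:=(u_t-\lambda)_+\wedge\lambda,\qquad\phi(z):=\lambda^{-1}\int_0^z\big((s-\lambda)_+\wedge\lambda\big)\,ds.
\]
Then $0\leq\phi(z)\leq z$ and
\[
-\frac d{dt}\sum_x\theta(x)\phi(u_t(x))=\lambda^{-1}\cE(w_t,u_t)\geq\lambda^{-1}\cE(w_t).
\]
Hence $\int_0^\infty\cE(w_t)\,dt\leq\lambda$. By \eqref{eq:DS} with $f=1$, the set $\{u_t>\lambda\}$ is finite for a.e.\ $t$. Every edge with $\nabla w_t\neq0$ meets this set. So \eqref{eq:sob} with $s=1$ and the Cauchy--Schwarz inequality give
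\[
\lambda\,|\{u_t\geq2\lambda\}|^{1-1/d}\leq c\,\|\nabla w_t\|_{\ell^1}\leq c\,\cE(w_t)^{1/2}\Big(\lambda^{-1}\sum_x\nu(x)u_t(x)\Big)^{1/2}.
\]
Integrating and applying \eqref{eq:DS} to $\nu(0)$, we find that for all large $T$ and all $\lambda>0$,
\[
\int_0^T\lambda\,|\{u_t\geq2\lambda\}|^{1-1/d}\,dt\leq c\sqrt T.
\]
Let $\lambda_j:=2^j\lambda$ and
\[
m_t:=\sum_xu_t(x)\ind_{\{u_t(x)\geq2\lambda\}}\leq\sum_{j\geq0}4\lambda_j|\{u_t\geq2\lambda_j\}|.
\]
By subadditivity of $z\mapsto z^{1-1/d}$,
\[
\frac1T\int_0^Tm_t^{1-1/d}\,dt\leq c\,T^{-1/2}\sum_{j\geq0}\lambda_j^{-1/d}\leq c\,(\lambda T^{d/2})^{-1/d}.
\]
The function $F(t):=\sum_x\theta(x)(u_t(x)-2\lambda)_+$ is at most one, and it is non-increasing by Jensen's inequality. For any $M>0$,
\[
F(t)\leq(Mm_t)^{1-1/d}+\sum_x\theta(x)\ind_{\{\theta(x)>M\}}u_t(x).
\]
Take $2\lambda=\Lambda T^{-d/2}$, average over $t\in[0,T]$ and use \eqref{eq:DS} again. This gives
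\[
F(T)\leq cM^{1-1/d}\Lambda^{-1/d}+a\,\E[\theta(0)\ind_{\{\theta(0)>M\}}]+o(1).
\]
It remains to choose first $M$ and then $\Lambda$ large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tv}]
It suffices to prove convergence along any sequence $t_n\to t>0$. Fix $\eps>0$ and let $\Lambda$ be as in Lemma~\ref{lem:ui}. Put
\[
s:=n^2t_n/2,\qquad v:=P_s(u_s\wedge\Lambda s^{-d/2}).
\]
For large $n$, Lemma~\ref{lem:ui} and \eqref{eq:spectral} give
\[
0\leq v\leq u_{2s}\wedge\Lambda s^{-d/2},\qquad\sum_x\theta(x)(u_{2s}-v)(x)\leq\eps,\qquad\cE(v)\leq\Lambda s^{-1-d/2}.
\]
For $y\in\R^d$ define
\[
\theta_n(y):=\theta(\lfloor ny\rfloor),\qquad U_n(y):=n^du_{2s}(\lfloor ny\rfloor),\qquad V_n(y):=n^dv(\lfloor ny\rfloor).
\]
The functions $V_n$ are uniformly bounded. Their variation on $Q:=[-K,K]^d$ is at most
\[
c\,n\,\cE(v)^{1/2}\nu(B(2Kn))^{1/2}\leq C.
\]
So every subsequence has a further subsequence along which $V_n\to V$ in $L^1_{\mathrm{loc}}$, with $V$ bounded. By the ergodic theorem and \eqref{eq:UI}, $\theta_n$ is locally uniformly integrable and converges weakly in $L^1_{\mathrm{loc}}$ to $1/a$. In particular $\int_Q\theta_n|V_n-V|\to0$.

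By Theorem~\ref{thm:qfclt}, the measures $\theta_nU_n\,dy$ converge weakly to $k_t\,dy$. The non-negative measures $\theta_n(U_n-V_n)\,dy$ have mass at most $\eps$ and converge vaguely to $(k_t-V/a)\,dy$. Hence $\int|k_t-V/a|\leq\eps$, and along the subsequence
\[
\limsup_{n\to\infty}\int_Q\theta_n|U_n-ak_t|\leq\eps+\lim_{n\to\infty}\int_Q\theta_n|V-ak_t|\leq2\eps.
\]
Since $\eps$ and the first subsequence were arbitrary, $\int_Q\theta_n|U_n-ak_t|\to0$.

On $Q$ we may replace $k_t(y)$ by $k_{t_n}(\lfloor ny\rfloor/n)$, by uniform continuity. The contribution of $Q^c$ is small for large $K$, uniformly in large $n$. For $U_n$ this follows from Theorem~\ref{thm:qfclt}, and for the Gaussian term from the bound $\theta(B(R))\leq CR^d$, $R\geq1$.
\end{proof}

\section{Local Limit Theorem under General Speed Measure}\label{sec:llt}

\subsection{Exit Time and Exit Position}
The two propositions in this subsection hold for arbitrary positive $\om$ and $\theta$. The first is a discrete form of the level set method of Talenti \cite{Ta76}.

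\begin{proposition}\label{prop:time}
Let $q,r\in[1,\infty]$ and $\gamma:=2/d-1/q-1/r$. Suppose that $\gamma>0$, or that $d=2$, $\gamma=0$ and $r>1$. There is $c=c(d,q,r)$ such that for every finite $A\subset\Z^d$,
\[
\max_xE_x[T_A]\leq c\,|A|^\gamma\,\|\nu\|_{\ell^q(A)}\,\|\theta\|_{\ell^r(A)}.
\]
\end{proposition}

\begin{proof}
The function $v(x):=E_x[T_A]$ satisfies $\cE(v,w)=\sum_x\theta(x)w(x)$ for all $w$ supported in $A$. List the points of $A$ as $x_1,x_2,\dots$ in order of decreasing $v$. Let $t_j:=v(x_{2^j})$ if $2^j\leq|A|$, and $t_j:=0$ otherwise. For $j\geq0$ with $2^j\leq|A|$, define
\[
h_j:=t_j-t_{j+1},\qquad w_j:=(v-t_{j+1})_+\wedge h_j,\qquad A_j:=\{x_i:i<2^{j+1}\}.
\]
Then $w_j$ is supported in $A_j$ and equals $h_j$ on at least $2^j$ points. Moreover $\sum_jw_j=v$ and $\sum_jh_j=\max v$.

Set $\lambda_j(e):=\nabla w_j(e)/\nabla v(e)$, with $0/0:=0$. Then $\lambda_j\geq0$, $\sum_j\lambda_j\leq1$, and $\lambda_j$ vanishes on edges not meeting $A_j$. By \eqref{eq:sob} and the Cauchy--Schwarz and H\"older inequalities,
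\begin{equation}\label{eq:level}
h_j^2\,2^{2j(1-1/d)}\leq c\,\|\nabla w_j\|_{\ell^1}^2\leq c\,\cE(v,w_j)\sum_e\frac{\lambda_j(e)}{\om(e)}\leq c\,h_j\,\theta(A_j)\,2^{j(1-1/q)}\beta_j.
\end{equation}
Here $\beta_j:=(\sum_e\lambda_j(e)\om(e)^{-q})^{1/q}$ if $q<\infty$, and $\beta_j:=\|\nu\|_{\ell^\infty(A)}$ if $q=\infty$. In both cases $\|\beta\|_{\ell^q}\leq\|\nu\|_{\ell^q(A)}$.

Let $\alpha_j:=2^{-j(1-1/r)}\theta(A_j)$. With $A_{-1}:=\emptyset$, H\"older's inequality gives
\[
\alpha_j\leq\sum_{i\leq j}2^{-(j-i)(1-1/r)}\|\theta\|_{\ell^r(A_i\setminus A_{i-1})}.
\]
Since $r>1$ in all cases considered, Young's convolution inequality yields $\|\alpha\|_{\ell^r}\leq c\|\theta\|_{\ell^r(A)}$.

Now \eqref{eq:level} says that $h_j\leq c\,2^{j\gamma}\alpha_j\beta_j$. If $\gamma>0$ we sum the geometric series. If $\gamma=0$ and $d=2$, then $q$ and $r$ are conjugate and we apply H\"older's inequality.
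\end{proof}

The next estimate does not involve $\theta$. The gain of one dimension, obtained by applying the Sobolev inequality on a well-chosen hypersurface, is an idea taken from Bella and Sch\"affner \cite{BS21,BS20}. Applying it to the Green function avoids any iteration.

\begin{proposition}\label{prop:dist}
Let $\kappa:=2/(d-1)-1/p-1/q$. Suppose that $d=2$ and $p=q=1$, or that $d\geq3$, $p,q\in(1,\infty)$ and $\kappa>0$. There is $c=c(d,p,q)$ such that for every finite $A\subset\Z^d$, $x\in A$ and $L\in\N$,
\[
P_x\Big[\max_{t\leq T_A}|X_t-x|\geq L\Big]\leq c\,L^{-d/(d-1)}\Big(|A|^\kappa\,\|\mu\|_{\ell^p(A)}\,\|\nu\|_{\ell^q(A)}\Big)^{1/2}.
\]
\end{proposition}

\begin{proof}
We may take $x=0$ and treat each of the $2d$ coordinate directions separately. After replacing $A$ by $A\cap\{y_1<L\}$, we must bound $\pi:=P_0[X_{T_A}\cdot e_1=L]$.

Let $g\geq0$ be the Green function of $A$ with pole at $0$. It vanishes off $A$, and $\cE(g,f)=f(0)$ for all $f$ supported in $A$. For $z\neq0$, the sum $\sum_y\om(y,z)(g(y)-g(z))$ equals $P_0[X_{T_A}=z]$, both for $z\in A$ and for $z\notin A$. Let $H_j:=\{y_1=j\}$ and $A_j:=A\cap H_j$. Summing over all $z$ with $z_1>j$ gives
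\begin{equation}\label{eq:flux}
\pi\leq\sum_{y\in A_j}\om(y,y+e_1)\big(g(y)-g(y+e_1)\big)_+,\qquad0\leq j<L.
\end{equation}

Put
\[
V:=|A|/L,\qquad\bar\mu:=L^{-1/p}\|\mu\|_{\ell^p(A)},\qquad\bar\nu:=L^{-1/q}\|\nu\|_{\ell^q(A)}.
\]
Since $2+\kappa+1/p+1/q=2d/(d-1)$, our claim is that $\pi^2\leq cL^{-2}V^\kappa\bar\mu\bar\nu$.

For a function $w$, let $\cE_j(w)$ be its energy on the edges inside $H_j$ or between $H_j$ and $H_{j+1}$. By Markov's inequality there is $j\in\{0,\dots,L-1\}$, depending on $w$, such that
\begin{equation}\label{eq:slice}
\cE_j(w)\leq5\,\cE(w)/L,\quad|A_j|\leq5V,\quad\|\mu\|_{\ell^p(A_j)}\leq5\bar\mu,\quad\|\nu\|_{\ell^q(A_j)}\leq5\bar\nu.
\end{equation}

\emph{Case $d=2$.} Let $\lambda:=26\bar\nu/L$ and $w:=(g/\lambda)\wedge1$. Then $\cE(w)\leq\lambda^{-1}\cE(g,w)\leq1/\lambda$. Choose $j$ as in \eqref{eq:slice}. As $H_j$ is a line,
\[
\max_{H_j}w^2\leq\cE_j(w)\,\nu(A_j)\leq25\bar\nu/(\lambda L)<1.
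\]
Thus $g<\lambda$ on $H_j$, and each increment of $g$ in \eqref{eq:flux} is at most $\lambda|\nabla w|$. Hence
\[
\pi^2\leq\lambda^2\cE_j(w)\mu(A_j)\leq cL^{-2}\bar\mu\bar\nu.
\]

\emph{Case $d\geq3$.} Let $p_*:=p/(p-1)$ and $s:=2q/(q+1)\in(1,2)$. Define $\sigma$ by $1/\sigma=1/s-1/(d-1)$. Then $2/\sigma=1/p_*-\kappa$, so $\beta:=\sigma/(2p_*)>1$. Set
\[
\Psi(z):=(1+z)^{1/(1+\beta)}-1,\qquad\lambda:=\bar\nu V^{-2/\sigma}/L,\qquad w:=\Psi(g/\lambda).
\]
Because $\beta>1$, the function $\Theta(z):=\int_0^z(\Psi')^2$ is bounded. By the Cauchy--Schwarz inequality,
\[
(\Psi(z)-\Psi(z'))^2\leq(z-z')(\Theta(z)-\Theta(z')).
\]
Therefore $\cE(w)\leq\lambda^{-1}\cE(g,\Theta(g/\lambda))\leq c/\lambda$.

Choose $j$ as in \eqref{eq:slice}. By \eqref{eq:sob} on $H_j\cong\Z^{d-1}$ and H\"older's inequality,
\[
\|w\|^2_{\ell^\sigma(H_j)}\leq c\,\|\nu\|_{\ell^q(A_j)}\cE_j(w)\leq c\,\bar\nu/(\lambda L)=c\,V^{2/\sigma}.
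\]
Hence $\sum_{y\in A_j}(1+w(y))^\sigma\leq cV$. The function $\Psi$ is concave and $\Psi'=(1+\beta)^{-1}(1+\Psi)^{-\beta}$, so
\[
\big(g(y)-g(y+e_1)\big)_+\leq(1+\beta)\,\lambda\,(1+w(y))^\beta\,|w(y)-w(y+e_1)|.
\]
We insert this into \eqref{eq:flux} and use $2\beta p_*=\sigma$ to obtain
\[
\pi^2\leq c\,\lambda^2\cE_j(w)\sum_{y\in A_j}\mu(y)(1+w(y))^{2\beta}\leq c\,\frac\lambda L\,\bar\mu\,V^{1/p_*}=cL^{-2}V^\kappa\bar\mu\bar\nu.\qedhere
\]
\end{proof}

For the rest of this section we work under the hypotheses of Theorem~\ref{thm:llt}. Admissibility is used only through the following lemma.

\begin{lemma}\label{lem:thin}
For all $K,\eps>0$ there is $\delta>0$ such that, for $\bP$-a.e.\ $\om$ and all large real $n$, the following holds. If $A\subset B(Kn)$ and $\theta(A)\leq\delta n^d$, then for every $x$,
\[
P_x\Big[T_A\leq\eps n^2\ \text{ and }\ \max_{t\leq T_A}|X_t-x|\leq\eps n\Big]\geq1-\eps.
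\]
\end{lemma}

\begin{proof}
For such $A$ we have
\[
|A|\leq|\{x\in B(Kn):\theta(x)<\sqrt\delta\}|+\sqrt\delta\,n^d.
\]
By the ergodic theorem, $n^{-d}|A|$ is therefore arbitrarily small if $\delta$ is small and $n$ is large. Proposition~\ref{prop:time} gives
\[
n^{-2}E_x[T_A]\leq c\,\big(n^{-d}|A|\big)^\gamma\,\big(n^{-d/q}\|\nu\|_{\ell^q(A)}\big)\big(n^{-d/r}\|\theta\|_{\ell^r(A)}\big).
\]
Each of the last two factors is bounded, and by \eqref{eq:UI} it is small if its exponent is finite. If $\gamma=0$, at least one of $q$ and $r$ is finite. So the right-hand side is small in all cases.

To apply Proposition~\ref{prop:dist}, take $p=q=1$ if $d=2$. If $d\geq3$, lower $p$ and $q$ to finite values while keeping $\kappa>0$. The probability of a displacement larger than $\eps n$ is then at most
\[
c\,\eps^{-d/(d-1)}\Big(\big(n^{-d}|A|\big)^\kappa\big(n^{-d/p}\|\mu\|_{\ell^p(A)}\big)\big(n^{-d/q}\|\nu\|_{\ell^q(A)}\big)\Big)^{1/2}.
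\]
This is also small, by \eqref{eq:UI}.
\end{proof}

\subsection{Heat Kernel Upper Bound}

\begin{proposition}\label{prop:upper}
For $\bP$-a.e.\ $\om$ there is $C<\infty$ such that $u_t(x)\leq C(\sqrt t\vee|x|)^{-d}$ for all $t>0$ and $x\in\Z^d$.
\end{proposition}

\begin{proof}
For $R>0$ let
\[
m(R):=\sup\{u_t(x):\sqrt t\vee|x|\geq R\}\leq1/\theta(0),
\]
and put $\eps:=2^{-d-2}$. By Theorem~\ref{thm:qfclt} there is $\eta\in(0,1)$ such that the events
\[
G_N:=\Big\{\om:P_0^\om\Big[\max_{s\leq\eta\rho^2}|X_s|\geq\rho/8\Big]\leq\eps\text{ for all }\rho\geq N\Big\}
\]
satisfy $\bP(G_N)\to1$. Let $\delta$ be given by Lemma~\ref{lem:thin} for $K=2$ and tolerance $\eps\wedge(\eta/2)$.

Consider a point $(t,x)$ for which $\rho:=\sqrt t\vee|x|$ is large. Let $S$ be the first time at which $|X_s-x|\geq\rho/4$. Up to and including time $S$ we have $|X_s-x|\leq\rho/2$.

\emph{Step 1: $t\leq\eta\rho^2$.} In this case $|x|=\rho$. Let
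\[
A:=\{y\in B(2\rho):\tau_y\om\notin G_N\},
\]
with $N$ fixed and large. By the ergodic theorem, $\theta(A)\leq\delta\rho^d$ for all large $\rho$. With probability at least $1-\eps$, the walk started at $x$ leaves $A$ without moving further than $\rho/16$, and so at a point $y$ with $\tau_y\om\in G_N$. The strong Markov property gives $P_x[S\leq\eta\rho^2]\leq2\eps$. Since $u_0$ vanishes away from the origin, \eqref{eq:stop} with $\sigma=S\wedge t$ yields
\[
u_t(x)\leq2\eps\,m(\rho/2).
\]

\emph{Step 2: $t>\eta\rho^2$.} Let
\[
u^*:=\sup_{s\in[t/2,t]}u_s\leq u_{t/2}+\int_{t/2}^t|\partial_su_s|\,ds.
\]
By \eqref{eq:spectral}, $\|u^*\|_\theta\leq3\|u_{t/4}\|_\theta$. Moreover,
\[
\|u_{t/4}\|_\theta^2\leq\sup_yu_{t/4}(y)\leq m(\sqrt\eta\rho/2).
\]
Set
\[
\lambda:=3\big(m(\sqrt\eta\rho/2)/(\delta\rho^d)\big)^{1/2},\qquad A:=\{y\in B(2\rho):u^*(y)>\lambda\}.
\]
By Chebyshev's inequality, $\theta(A)\leq\delta\rho^d$.

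We apply \eqref{eq:stop} with $\sigma=T_A\wedge S\wedge(t/2)$. We always have $\sqrt{t-\sigma}\vee|X_\sigma|\geq\rho/2$. By Lemma~\ref{lem:thin}, with probability at least $1-\eps$ we have $\sigma=T_A$ and $X_\sigma\in B(2\rho)\setminus A$. Thus
\[
u_t(x)\leq\lambda+\eps\,m(\rho/2).
\]

\emph{Step 3.} Since $m$ is non-increasing, Steps 1 and 2 show that for all $R\geq R_0(\om)$,
\[
m(R)\leq c\,R^{-d/2}m(\sqrt\eta R/2)^{1/2}+2\eps\,m(R/2).
\]
The quantity $\Phi(R):=\sup_{0<\rho\leq R}\rho^dm(\rho)$ is finite. By the choice of $\eps$, it satisfies
\[
\Phi(R)\leq R_0^d/\theta(0)+c\,\Phi(R)^{1/2}+\tfrac12\Phi(R).
\]
Hence $\Phi$ is bounded.
\end{proof}

\subsection{Proof of the Local Limit Theorem}

\begin{proof}[Proof of Theorem~\ref{thm:llt}]
Let $I:=[T_1/2,T_2]$ and $B_n:=B((K+2)n)$. For $z\in B_n$ and $s\in I$ set
\[
f_z(s):=n^du_{n^2s}(z)-ak_s(z/n).
\]
By Proposition~\ref{prop:upper}, $|f_z|\leq C$ and $\|u_t\|_\theta^2\leq Ct^{-d/2}$. Together with \eqref{eq:spectral}, this gives $n^{-d}\sum_{z\in B_n}\theta(z)|f_z'(s)|^2\leq C$ on $I$. For $0<h\leq|I|$ we have the elementary bound
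\[
\sup_I|f_z|\leq h^{-1}\int_I|f_z|+h^{1/2}\Big(\int_I|f_z'|^2\Big)^{1/2}.
\]
Theorem~\ref{thm:tv} therefore shows that
\[
\limsup_{n\to\infty}\,n^{-d}\sum_{z\in B_n}\theta(z)\sup_I|f_z|\leq Ch^{1/2}.
\]
Since $h$ is arbitrary, the left-hand side is zero.

Fix $0<\eps<(1\wedge T_1)/2$ and let $A_n:=\{z\in B_n:\sup_I|f_z|>\eps\}$. Then $\theta(A_n)=o(n^d)$, so Lemma~\ref{lem:thin} applies to $A_n$ for large $n$.

Let $|x|\leq K$ and $t\in[T_1,T_2]$. Start the walk at $\lfloor nx\rfloor$ and let $\sigma:=T_{A_n}\wedge\eps n^2$. With probability at least $1-\eps$, the point $X_\sigma$ lies in $B_n\setminus A_n$ and within distance $\eps n$ of $\lfloor nx\rfloor$. On this event, the Lipschitz continuity of $k$ on $I\times\R^d$ gives
\[
\big|n^du_{n^2t-\sigma}(X_\sigma)-ak_t(x)\big|\leq C(\eps+1/n).
\]
On the complement, the left-hand side is at most $C$ by Proposition~\ref{prop:upper}. So \eqref{eq:stop} shows that the supremum in \eqref{eq:llt} is at most $C(\eps+1/n)$, with $C$ independent of $\eps$ and $n$.
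\end{proof}

\section{Optimality of the Moment Conditions}\label{sec:sharp}

\subsection{Construction of the Environment}
A \emph{pattern} is a finite set $\Lambda\ni0$, together with conductances on the edges meeting $\Lambda$ and a speed measure on $\Lambda$. These data determine the walk up to time $T_\Lambda$.

For each integer $i\geq2$ we will construct patterns $\Lambda=\Lambda_{i,n}$, indexed by all sufficiently large powers of two $n$. They will satisfy $\operatorname{diam}\Lambda\leq n/2$, $|\Lambda|=o(n^d)$ as $n\to\infty$, and
\begin{equation}\label{eq:cost}
\sum_{e\cap\Lambda\neq\emptyset}\big(\om(e)^p+\om(e)^{-q}\big)+\sum_{x\in\Lambda}\theta(x)^r\leq c\,2^{-i}n^d,
\end{equation}
with $c$ independent of $i$ and $n$. If $p$, $q$ or $r$ is infinite, we omit the corresponding term and require $\om\leq1$, $\om\geq1$ or $\theta\equiv1$, respectively. In the CSRW case we set $\theta=\mu$ and impose no separate condition on $\theta$.

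We call the family a \emph{trap} if
\begin{equation}\label{eq:trap}
\max_xE_x[T_\Lambda]\geq i\,n^2,
\end{equation}
and a \emph{funnel} if
\begin{equation}\label{eq:funnel}
P_0\Big[T_\Lambda\leq n^2/i,\ \big|X_{T_\Lambda}-\tfrac n2e_1\big|\leq n/i\Big]\geq\tfrac13.
\end{equation}
As in \cite{BBT16}, we superpose randomly shifted periodic structures on rapidly growing scales.

\begin{lemma}\label{lem:env}
Given a trap or a funnel, there are $\bP$ and $\theta$ satisfying Assumption~\ref{ass:main} and \eqref{eq:M} for which \eqref{eq:llt} fails almost surely.
\end{lemma}

\begin{proof}
\emph{Step 1: the environment.} Let $n_1:=1$. Choose powers of two $n_2<n_3<\dots$ inductively, so large that at most $2^{-i}n_i^d$ points lie within distance $in_{i-1}$ of $\Lambda_{i,n_i}$. Let $U$ be Haar distributed on $\Z_2^d$, where $\Z_2$ denotes the $2$-adic integers. The group $\Z^d$ acts ergodically on $\Z_2^d$ by translation. Place a copy of $\Lambda_{i,n_i}$ at every $z\in\Z^d$ with $z+U\equiv0\pmod{n_i}$.

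The probability that a copy with index $i$ meets $B(in_{i-1})$ is at most $2^{-i}$. Almost surely, this happens for only finitely many $i$. So each vertex and each edge meets finitely many copies, and we give it the value prescribed by the copy with the largest index.

At all other vertices put $\theta:=1$, or $\theta:=\mu$ in the CSRW case. To all other edges $\{x,x+e_l\}$ assign the conductance $\beta(U+x)$, where $\beta:\Z_2^d\to[1,2]$ is a Borel injection. Almost surely such edges exist, and their conductances avoid the countably many values used in the patterns. Hence $U$, and with it $\theta$, is a measurable function of $\om$ that commutes with shifts. The environment is stationary and ergodic, and summing \eqref{eq:cost} over $i$ gives \eqref{eq:M}.

Almost surely, for all large $i$, no copy with index larger than $i$ meets $B(in_i+1)$. All copies with index $i$ inside $B(in_i)$ are then unaltered. Fix such an $\om$, write $n=n_i$, and suppose that \eqref{eq:llt} holds.

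\emph{Step 2: traps.} Take a copy $\Lambda\subset B(2n)$ with index $i$, and let $x_i$ maximise $x\mapsto E_x[T_\Lambda]$. For $T>0$, the Markov property gives
\[
E_{x_i}[T_\Lambda]\leq Tn^2+P_{x_i}[T_\Lambda>Tn^2]\,E_{x_i}[T_\Lambda].
\]
By \eqref{eq:trap}, $P_{x_i}[T_\Lambda>Tn^2]\geq1-T/i$. So \eqref{eq:stop} yields
\[
u_{(1+T)n^2}(x_i)\geq(1-T/i)\min_{B(2n)}u_{n^2}.
\]
Letting $i\to\infty$, we get $k_{1+T}(0)\geq\min_{|y|\leq2}k_1(y)$. This is false for large $T$.

\emph{Step 3: funnels.} Let $Q(y):=y\cdot(\Sigma^2)^{-1}y$. Choose $R$ so large that $Q(y)>Q(y+e_1/2)$ whenever $|y+Re_1|\leq1$. There is a copy with index $i$ placed at a point $x_i$ with $|x_i/n+Re_1|\leq1$. Along a subsequence, $x_i/n\to y$.

We apply \eqref{eq:stop} with $\sigma=T_\Lambda\wedge(n^2/i)$, and use \eqref{eq:funnel} and \eqref{eq:llt}. This gives
\[
k_t(y)\geq\tfrac13k_t(y+e_1/2)\qquad\text{for every }t>0,
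\]
which is false for small $t$.
\end{proof}

\subsection{Traps}

\begin{proposition}\label{prop:trap}
Suppose that $1/q+1/r>2/d$, or that $d\geq3$ and $1/q+1/r=2/d$, or that $(d,q,r)=(2,\infty,1)$. Then a trap exists for every $p$. If $p=r$, there is also one with $\theta=\mu$.
\end{proposition}

\begin{proof}
\emph{Step 1: a pattern of fixed size.} We first find a pattern $(\bar\Lambda,\bar\om,\bar\theta)$, independent of $n$, with
\[
\sum\bar\om^{-q}+\sum\bar\theta^r\leq c.
\]
If $q=\infty$ or $r=\infty$, the corresponding term is omitted and $\bar\om\equiv1$ or $\bar\theta\equiv1$, respectively. Let $\bar v$ denote its mean exit time. In the two critical cases, we show that $\bar v(0)$ can be made arbitrarily large with $c$ fixed.

If $1/q+1/r>2/d$, take $\bar\Lambda=\{0\}$ and $\bar\om=\bar\theta=1$.

If $(d,q,r)=(2,\infty,1)$, take $\bar\Lambda=B(R)$, $\bar\om=1$ and $\bar\theta(x)=2^{-|x|}$. Then $\bar v(0)\to\infty$ as $R\to\infty$, by recurrence.

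In the remaining case let $\langle x\rangle:=(1+x\cdot x)^{1/2}$ and $\bar\Lambda:=\{\langle x\rangle\leq R\}$, and set
\[
\bar\theta(x):=\big(\langle x\rangle^d\log R\big)^{-1/r},\qquad\bar\om(x,y):=\big(\langle\tfrac{x+y}2\rangle^d\log R\big)^{1/q}.
\]
The required sums are bounded uniformly in $R\geq2$. For $f(x):=\log(R/\langle x\rangle)$, Taylor's formula gives
\[
\Big|\sum_{y\sim x}\bar\om(x,y)\big(f(y)-f(x)\big)\Big|\leq c\,\langle x\rangle^{d/q-2}(\log R)^{1/q}=c\,\bar\theta(x)(\log R)^{2/d}.
\]
Since $f(0)=\log R$ and $f<0$ off $\bar\Lambda$, Dynkin's formula yields $\bar v(0)\geq c(\log R)^{1-2/d}$. This tends to infinity because $d\geq3$.

\emph{Step 2: scaling.} Let $N:=2^{-i}n^d$ and
\[
\Lambda:=\bar\Lambda,\qquad\om:=N^{-1/q}\bar\om,\qquad\theta:=N^{1/r}\bar\theta.
\]
For large $n$ we have $\om\leq1$, and \eqref{eq:cost} holds. The mean exit time is $N^{1/q+1/r}\bar v$. In the supercritical case, \eqref{eq:trap} holds for large $n$. In the critical cases it holds once $\bar v(0)\geq i\,2^{2i/d}$.

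\emph{Step 3: the CSRW.} Let $p=r$. Replace each $z\in\Z^d$ by the block $2z+\{0,1\}^d$, and let $\Lambda$ be the union of the blocks of all $z\in\bar\Lambda$. Give the edges inside block $z$ the conductance $N^{1/r}\bar\theta(z)$. Give the $2^{d-1}$ edges between blocks $z$ and $z'$ the conductance $N^{-1/q}\bar\om(z,z')$. Then \eqref{eq:cost} holds for large $n$.

Let $\cE_{\mathrm{in}}$ and $\cE_{\mathrm{out}}$ be the forms on these two classes of edges, with the powers of $N$ removed. With $\theta=\mu$, the function $v_N(x):=N^{-1/q-1/r}E_x[T_\Lambda]$ satisfies
\[
N^{1/q+1/r}\cE_{\mathrm{in}}(v_N,f)+\cE_{\mathrm{out}}(v_N,f)=\sum_{z\in\bar\Lambda}\ \sum_{x\in2z+\{0,1\}^d}\big(d\,\bar\theta(z)+o(1)\big)f(x)
\]
for all $f$ supported in $\Lambda$, as $N\to\infty$. Taking $f=v_N$ shows that $v_N$ is bounded and that its limit points are constant on blocks. Taking $f$ constant on blocks then identifies the limit on block $z$ as $2d\,\bar v(z)$. So \eqref{eq:trap} holds for large $n$, as in Step~2.
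\end{proof}

\subsection{Funnels}\label{sec:funnel}
In a finite network, for disjoint sets $Z$ and $W$ not containing $x$,
\begin{equation}\label{eq:network}
P_x[\text{the walk hits $Z$ before $W$}]\leq\Ceff(x,Z)/\Ceff(x,W),
\end{equation}
where $\Ceff$ is the effective conductance. This standard bound follows by decomposing the path into excursions from $x$. For this and for the Dirichlet and Thomson principles, see \cite[Chapter~2]{LP16}.

\begin{proposition}\label{prop:funnel}
Let $d\geq3$, $q>d/2$ and $1/p+1/q=2/(d-1)$. Then there is a funnel with $\theta\equiv1$.
\end{proposition}

\begin{proof}
Note that $p<\infty$. Fix $i$, put $\eps:=2^{-i}$ and $N:=\eps n^{d-1}$, and write $x=(x_1,x')$. The symbols $O(\cdot)$ and $o(\cdot)$ refer to $n\to\infty$ with all other parameters fixed. Constants $c$ depend only on $d$, $p$ and $q$.

We will construct $\Lambda\subset\{0\leq x_1<n/2,\ |x'|=O(1)\}$ satisfying \eqref{eq:cost} and
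\begin{equation}\label{eq:through}
P_0[X_{T_\Lambda}\cdot e_1=n/2]\geq1/2.
\end{equation}
This is enough. Indeed, $|\Lambda|=O(n)$ and $\|\nu\|_{\ell^q(\Lambda)}=O(n^{d/q})$. Since $q>d/2$, Proposition~\ref{prop:time} with $r=\infty$ gives
\[
E_0[T_\Lambda]=O(n^{2/d+(d-1)/q})=o(n^2).
\]
So \eqref{eq:funnel} holds for large $n$.

\emph{Step 1: the pattern for $p>1$.} Let $J$ be a large power of two. Choose an integer $\Gamma\geq2$ with $\Gamma^{(d-1)(1-1/p)}\geq J^2$. Put $\ell:=n/(2J)$. For $0\leq j<J$ define $\rho_j:=\Gamma^j$ and
\[
\Lambda_j:=\{j\ell\leq x_1<(j+1)\ell,\ |x'|<2\rho_j\},\qquad a_j:=(N\rho_j^{1-d})^{1/p},\qquad b_j:=(N\rho_j^{1-d})^{-1/q}.
\]
Let $\Lambda:=\bigcup_j\Lambda_j$. An edge meeting $\Lambda$ has \emph{generation} $j$ if the smaller first coordinate of its endpoints lies in $[j\ell,(j+1)\ell)$. Such an edge is a \emph{core edge} if both endpoints satisfy $|x'|\leq\rho_j$.

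Core edges of generation $j$ get conductance $a_j$, and the other edges of generation $j$ get $b_j$. The edges entering $\Lambda$ from $\{x_1=-1\}$ get $b_0$. For large $n$ we have $b_j\leq1\leq a_j$. Generation $j$ has at most $c\ell\rho_j^{d-1}$ edges, so it contributes at most $c\ell N$ to \eqref{eq:cost}. The total is at most $c\eps n^d$, with $c$ independent of $J$.

Set $C_j:=a_j\rho_j^{d-1}/\ell$ and $L_j:=b_j\rho_j^{d-3}\ell$. These measure the conductance along the $j$-th core and the conductance through its sheath. By the relation between $p$ and $q$ and the choice of $\Gamma$,
\begin{equation}\label{eq:ratios}
\frac{L_j}{C_j}=\frac{\eps^{-2/(d-1)}}{4J^2},\qquad\frac{C_{j-1}}{C_j}\leq\frac1{J^2},\qquad\frac{\max_lb_l}{C_j}=O(1/n).
\end{equation}

\emph{Step 2: crossing one segment.} Let $x$ satisfy $x_1=j\ell$ and $|x'|\leq\rho_j$. Put
\[
D:=\Lambda_{j-1}\cup\Lambda_j,\qquad W:=\{y_1=(j+1)\ell,\ |y'|<2\rho_j\},
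\]
and let $Z$ be the rest of the outer boundary of $D$. For $j=0$, all terms with index $j-1$ are omitted. We work in the network of edges meeting $D$.

To bound $\Ceff(x,W)$ from below, spread a unit flow from $x$ evenly over the set $\{y_1=j\ell,\ |y'|\leq\rho_j\}$. Using core edges in this set, this costs energy $O(1/a_j)=o(1/C_j)$. Continuing along straight lines to $W$ costs at most $1/C_j$. By Thomson's principle, $\Ceff(x,W)\geq C_j/2$ for large $n$.

To bound $\Ceff(x,Z)$ from above, let $\eta_j(y'):=1\wedge(2-|y'|/\rho_j)_+$ and
\[
\psi(y):=\begin{cases}\eta_j(y'),&y\in\Lambda_j\cup W,\\ \big(y_1/\ell-j+1\big)\,\eta_{j-1}(y'),&y\in\Lambda_{j-1},\\ 0,&y\in Z.\end{cases}
\]
Then $\psi(x)=1$. The energy of $\psi$ consists of three parts.
\begin{itemize}
\item Edges orthogonal to $e_1$ contribute at most $c(L_j+L_{j-1})$, since $\nabla\psi$ vanishes on those in the cores.
\item Core edges parallel to $e_1$ contribute at most $cC_{j-1}$.
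\item The other edges parallel to $e_1$ contribute $O(\max_lb_l)$. Indeed, there are $O(n)$ of them, and $|\nabla\psi|\leq1/\ell$ on all but $O(1)$.
\end{itemize}
By the Dirichlet principle, \eqref{eq:network} and \eqref{eq:ratios}, for large $n$,
\[
P_x[X_{T_D}\notin W]\leq c\,\eps^{-2/(d-1)}J^{-2}.
\]
Since $2\rho_j\leq\rho_{j+1}$, every point of $W$ is an allowed starting point for the next segment. By the strong Markov property, the walk started at $0$ crosses all $J$ segments with probability at least $1-c\,\eps^{-2/(d-1)}/J$. Choosing $J$ large gives \eqref{eq:through}.

\emph{Step 3: the case $p=1$.} Here necessarily $d=3$ and $q=\infty$. By recurrence, there are $R$ and a function $\eta$ on $\Z^2$, supported in $\{|y'|\leq R\}$, with $\eta(0)=1$ and $\|\nabla\eta\|_{\ell^2}^2\leq\eps$. Let
\[
\Lambda:=\{0\leq x_1<n/2,\ |x'|\leq R\}.
\]
Give the $n/2$ edges on the segment from $0$ to $\frac n2e_1$ the conductance $N=\eps n^2$, and all other edges the conductance $1$. Then \eqref{eq:cost} holds.

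Let $W:=\{y_1=n/2,\ |y'|\leq R\}$, and let $Z$ be the rest of the outer boundary of $\Lambda$. The segment alone gives $\Ceff(0,W)\geq2\eps n$. The test function equal to $\eta(y')$ on $\Lambda\cup W$ and to $0$ on $Z$ gives $\Ceff(0,Z)\leq\eps n/2+O(1)$. So \eqref{eq:through} follows from \eqref{eq:network}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:sharp}}
If the hypothesis of Proposition~\ref{prop:trap} holds, we apply Lemma~\ref{lem:env} to the trap. This covers all non-admissible triples in $d=2$, and all non-admissible triples with $r=p$.

Otherwise we have $d\geq3$, $1/q+1/r<2/d$ and $1/p+1/q\geq2/(d-1)$. In particular $q>d/2$, so we can increase $p$ until $1/p+1/q=2/(d-1)$. This only strengthens \eqref{eq:M}. We then apply Lemma~\ref{lem:env} to the funnel from Proposition~\ref{prop:funnel}.

If $r=\infty$, both constructions give $\theta\equiv1$. If $r=p$, we may use the trap with $\theta=\mu$. \qed

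\begin{thebibliography}{99}

\bibitem{An25} S.~Andres. Homogenization theory of random walks in degenerate random environment. arXiv:2504.06690, 2025.

\bibitem{ACSY26} S.~Andres, X.~Chen, M.~Slowik and K.~Yin. Anchored Nash inequalities and heat kernel bounds for a class of random conductance models with long-range jumps. arXiv:2607.14718, 2026.

\bibitem{ADS15} S.~Andres, J.-D.~Deuschel and M.~Slowik. Invariance principle for the random conductance model in a degenerate ergodic environment. \emph{Ann. Probab.} 43, 2015.

\bibitem{ADS16} S.~Andres, J.-D.~Deuschel and M.~Slowik. Harnack inequalities on weighted graphs and some applications to the random conductance model. \emph{Probab. Theory Related Fields} 164, 2016.

\bibitem{AT21} S.~Andres and P.~A.~Taylor. Local limit theorems for the random conductance model and applications to the Ginzburg--Landau $\nabla\phi$ interface model. \emph{J. Stat. Phys.} 182, 2021. arXiv:1907.05311.

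\bibitem{AAKT26} S.~Armstrong, B.~Avelin, T.~Kuusi and A.~Turpeinen. Coarse ellipticity and De Giorgi--Nash--Moser theory in the optimal range. arXiv:2610.11879, 2026.

\bibitem{BBT16} M.~Barlow, K.~Burdzy and \'A.~Tim\'ar. Comparison of quenched and annealed invariance principles for random conductance model. \emph{Probab. Theory Related Fields} 164, 2016.

\bibitem{BH09} M.~T.~Barlow and B.~M.~Hambly. Parabolic Harnack inequality and local limit theorem for percolation clusters. \emph{Electron. J. Probab.} 14, 2009.

\bibitem{BS20} P.~Bella and M.~Sch\"affner. Quenched invariance principle for random walks among random degenerate conductances. \emph{Ann. Probab.} 48, 2020.

\bibitem{BS21} P.~Bella and M.~Sch\"affner. Local boundedness and Harnack inequality for solutions of linear nonuniformly elliptic equations. \emph{Comm. Pure Appl. Math.} 74, 2021.

\bibitem{BS22} P.~Bella and M.~Sch\"affner. Non-uniformly parabolic equations and applications to the random conductance model. \emph{Probab. Theory Related Fields} 182, 2022. arXiv:2009.11535.

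\bibitem{Bi11} M.~Biskup. Recent progress on the random conductance model. \emph{Probab. Surv.} 8, 2011.

\bibitem{BP07} M.~Biskup and T.~M.~Prescott. Functional CLT for random walk among bounded random conductances. \emph{Electron. J. Probab.} 12, 2007.

\bibitem{DF20} J.-D.~Deuschel and R.~Fukushima. Quenched tail estimate for the random walk in random scenery and in random layered conductance II. \emph{Electron. J. Probab.} 25, 2020.

\bibitem{Kr85} U.~Krengel. \emph{Ergodic Theorems}. De Gruyter, 1985.

\bibitem{LP16} R.~Lyons and Y.~Peres. \emph{Probability on Trees and Networks}. Cambridge University Press, 2016.

\bibitem{LZ88} T.~J.~Lyons and W.~Zheng. A crossing estimate for the canonical process on a Dirichlet space and a tightness result. \emph{Ast\'erisque} 157--158, 1988.

\bibitem{MP07} P.~Mathieu and A.~Piatnitski. Quenched invariance principles for random walks on percolation clusters. \emph{Proc. R. Soc. A} 463, 2007.

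\bibitem{Na58} J.~Nash. Continuity of solutions of parabolic and elliptic equations. \emph{Amer. J. Math.} 80, 1958.

\bibitem{Ta76} G.~Talenti. Elliptic equations and rearrangements. \emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4)} 3, 1976.

\end{thebibliography}

\end{document}
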